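\documentclass[a4paper,10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ka}{\mathfrak{k}}
\newcommand{\pe}{\mathfrak{p}}
\newcommand{\ag}{\mathfrak{a}}
\newcommand{\el}{\mathfrak{l}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\te}{\mathfrak{t}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\ub}{\bar{\mathfrak{u}}}
\newcommand{\qb}{\bar{\mathfrak{q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
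\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bV}{\mathbf{V}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The Mackey--Higson bijection for all real reductive groups,\\ and the isomorphism behind it}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Mackey--Higson bijection matches the tempered dual of a linear real reductive group $G$ with the unitary dual of its Cartan motion group $G_0$. We show that it comes from an isomorphism of algebras: once the Hecke algebras of $G$ and $G_0$ are filtered by lowest $K$-types, their layers are canonically isomorphic. The proof uses neither the Knapp--Zuckerman classification nor Vogan's, and requires no linearity or connectedness. It yields the bijection for every Lie group with reductive Lie algebra and finitely many components. It also shows that the two Hecke algebras have the same Hochschild homology.
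\end{abstract}

\section{Introduction}

\subsection{From an analogy to a bijection}

Let $G$ be a real reductive group, $K$ a maximal compact subgroup, and $\g_\R=\ka_\R\oplus\pe_\R$ the Cartan decomposition. Rescaling $\pe_\R$ makes $G$ degenerate to the \emph{Cartan motion group} $G_0=K\ltimes\pe_\R$. The unitary dual of $G_0$ has been known since 1949 \cite{Ma49}, whereas the tempered dual of $G$ took three more decades. Mackey nevertheless proposed in 1975 that the two should agree outside negligible sets \cite{Ma75}.

Higson found that they agree exactly when $G$ is complex semisimple \cite{Hi08}. Afgoustidis \cite{Af} then constructed a bijection for the real points of any connected reductive algebraic group, and extended it to the admissible duals. His proof combines three deep results: Vogan's theorem on tempered representations with real infinitesimal character, an irreducibility theorem of Harish-Chandra, and the Knapp--Zuckerman classification.

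\subsection{Later work, and two questions}

For linear groups the tempered bijection is now well understood. It gives a proof of the Connes--Kasparov isomorphism \cite{Af19}, it is continuous in one direction \cite{AA}, and it is induced by an embedding of $C^\star$-algebras \cite{CHR} which is a stratified equivalence \cite{AC}.

A first question, raised in \cite{Af}, is whether the hypothesis on $G$ can be removed. There are classification results for nonlinear groups \cite{V79} and for disconnected ones \cite{Du}. But the only extension of the bijection known to us is Skukalek's, to finite extensions of complex semisimple groups \cite{Sk}.

A second question is whether the bijection reflects an isomorphism. Higson showed for complex groups that the admissible duals are made of isomorphic algebraic varieties \cite{Hi11}, and Subag conjectured the same for real groups \cite{Su}. The strongest result is due to Gaudillot-Estrada \cite{GE}. He considers the Hecke algebra, over $\C[t]$, of the family joining $G$ to $G_0$, and filters it by lowest $K$-types. Using Delorme's work \cite{De}, he maps each layer to a constant family of algebras, by a morphism that induces a homeomorphism of primitive spectra. He deduces isomorphisms in periodic cyclic homology. He notes that his morphism is an isomorphism for $\mathrm{SL}(2,\R)$, and leaves the general case open. Thus the layers were known to be constant in $t$ at the level of spectra, but not as algebras.

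\subsection{Contents of this paper}

We answer both questions. Theorem \ref{main} states that every layer of the Hecke algebra is a constant family, with fibre a product of algebras
\[ \big(\Sym(\ag_\lambda)\otimes\End F\big)^{M'_\lambda}. \]
Here $\ag_\lambda$ is a vector space and $F$ is a finite-dimensional representation of a compact group $M'_\lambda$. The corresponding subquotients of the categories of \emph{all} $(\g,K)$-modules and \emph{all} $(\g_0,K)$-modules are therefore equivalent. Passing to simple objects gives a bijection of admissible duals, which preserves lowest $K$-types and their multiplicities.

In \S\ref{sec:temp} we identify this bijection in terms of parabolic induction, and show that it matches unitary representations of $G_0$ with tempered representations of $G$ (Theorem \ref{temp}). Apart from general facts on tempered representations, the only analytic input is the theory of the discrete series. The statements that \cite{Af} draws from the three results above become consequences, valid for nonlinear and disconnected groups. In \S\ref{sec:ext} we compare derived categories and Hochschild homology (Theorem \ref{derived}). We then remove the last restriction, the compactness of $K$ (Theorem \ref{all}).

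The method owes much to Vogan \cite{V79,V81}. The parameter $\lambda(\mu)$, the reduction to a quasisplit Levi subgroup, and the spectral sequence of Lemma \ref{restr} are his; the description of $\lambda(\mu)$ as a convex projection is Carmona's (see \cite{SV}). Proposition \ref{HC} is a relative of theorems of Delorme \cite{De}, Broer \cite{Br} and Oda \cite{Od}. For $G_0$, our decomposition is of the kind that \v{S}penko and Van den Bergh attach to the faces of a zonotope \cite{SVdB}. Our main observation is that one homological argument computes the layers exactly, and does so for all values of $t$ at once.

\section{Representations of the motion group, and $K$-types}

\subsection{Notation}\label{notation}

Until \S\ref{sec:centre}, a \emph{real reductive group} is a Lie group $G$, with finitely many components and reductive Lie algebra $\g_\R$, that carries the following data:
\begin{itemize}
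\item an involution $\theta$ of $\g_\R$, with eigenspace decomposition $\g_\R=\ka_\R\oplus\pe_\R$;
\item a compact subgroup $K$ with Lie algebra $\ka_\R$, normalizing $\pe_\R$, such that $(k,X)\mapsto k\exp X$ is a diffeomorphism from $K\times\pe_\R$ onto $G$;
\item a symmetric form, invariant under $G$ and $\theta$, negative definite on $\ka_\R$ and positive definite on $\pe_\R$.
\end{itemize}
We do not assume that $G$ is linear, or in Harish-Chandra's class, or that its derived group has finite centre. The centralizer of a subset of $\pe_\R$, or of $i\ka_\R$, is again a real reductive group. We drop the subscript $\R$ for complexifications, and identify $\g$ with its dual.

Fix a maximal abelian subspace $\ag_\R$ of $\pe_\R$. Let $M$ and $M'$ be its centralizer and normalizer in $K$. For $\chi\in\ag$, let $L_\chi$ and $K_\chi$ be the centralizers of $\chi$ in $G$ and $K$.

For $t\in\C$, let $\g_t$ be $\g$ with the bracket of two elements of $\pe$ multiplied by $t^2$ (compare \cite{BHS}). Thus $\g_1=\g$, and $\g_0$ is the complexified Lie algebra of $G_0$. For $t\neq0$, multiplication by $t$ on $\pe$ is an isomorphism $\phi_t:\g_t\to\g$. Let $\cC_t$ be the category of all $(\g_t,K)$-modules. For a finite-dimensional $K$-module $V$, the module
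\[ P_t(V)=U(\g_t)\otimes_{U(\ka)}V \]
represents the functor $\Hom_K(V,-)$ on $\cC_t$, so it is projective. Symmetrization identifies it, as a $K$-module, with $\Sym(\pe)\otimes V$.

An \emph{infinitesimal character} is a character of $Z(\g)^K$, that is, a semisimple orbit of $\mathrm{Int}(\g)\Ad(K)$ in $\g$. A representative $\Lambda$ in a $\theta$-stable Cartan subalgebra has real and imaginary parts with respect to $i\ka_\R\oplus\pe_\R$. Their lengths depend only on the orbit.

An irreducible unitary representation of $G^\circ$ is \emph{tempered} if its $K$-finite coefficients are $L^{2+\varepsilon}$ modulo the centre for all $\varepsilon>0$. A representation of $G$ is tempered if its restriction to $G^\circ$ is a sum of such. By \cite{CHH}, this amounts to weak containment in the regular representation; so unitary parabolic induction preserves temperedness.

\subsection{Mackey parameters}

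A \emph{Mackey parameter} is a pair $(\chi,\sigma)$ with $\chi\in\ag$ and $\sigma\in\widehat{K_\chi}$, taken up to conjugation by $K$. Call it \emph{tempered} if $\chi\in i\ag_\R$. Let $\bM_0(\chi,\sigma)$ be the module of $K$-finite vectors in $\Ind_{K_\chi\ltimes\pe_\R}^{G_0}(\sigma\otimes e^\chi)$. As a $K$-module it is $\Ind_{K_\chi}^K\sigma$.

\begin{theorem}[Mackey \cite{Ma49}, Champetier--Delorme \cite{CD}]\label{G0}
The map $\bM_0$ is a bijection from Mackey parameters onto irreducible $(\g_0,K)$-modules. Tempered parameters correspond to the unitary dual of $G_0$.
\end{theorem}

No connectedness is needed here. An irreducible module is finitely generated over $\Sym(\pe)$, so by Nakayama's lemma it is killed by the ideal of a closed $K_\C$-orbit in $\pe$. Such an orbit meets $\ag$ in one $M'$-orbit \cite{KR}, and the stabilizer of $\chi\in\ag$ is the complexification of $K_\chi$. The module is then the space of sections of an irreducible homogeneous bundle on the orbit.

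\subsection{The norm and the height of a $K$-type}\label{height}

Choose a Cartan subalgebra $\te$ of $\ka$ and positive roots, with half-sum $\rho_c$. We use the same letter for a $K$-type and for any one of its highest weights. Let $\Sigma$ be the list, with multiplicities, of the nonzero weights of $\te$ in $\g$. It is symmetric. Set
\[ \cZ=\sum_{\alpha\in\Sigma}[0,\tfrac12]\,\alpha\ \subset\ i\te_\R. \]
This polytope has support function $H\mapsto\frac14\tr_\g|\ad H|$. Its vertices are the points $\frac12\sum_{\alpha(H)>0}\alpha$ for generic $H$. They are half-sums of $\theta$-stable positive systems for the Cartan subalgebra centralizing $\te$, so they all have the same length.

Given a highest weight $\mu$, let $z$ be the point of $\cZ$ nearest to $\mu+2\rho_c$, and put
\[ \lambda(\mu)=\mu+2\rho_c-z,\qquad \|\mu\|=|\mu+2\rho_c|,\qquad \ell(\mu)=|\lambda(\mu)|. \]
We call $\|\mu\|$ the \emph{norm} and $\ell(\mu)$ the \emph{height} of the $K$-type. As in \cite{Af}, the \emph{lowest} $K$-types of a module are those of smallest norm. We write $\ell(X)$ for the smallest height of a $K$-type of $X$.

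For $\lambda\in i\te_\R$, decompose $\g=\ub\oplus\el\oplus\uu$ according to the sign of the eigenvalues of $\ad\lambda$. Let $L$ and $K_L$ be the centralizers of $\lambda$ in $G$ and $K$. Write $\uu_k=\uu\cap\ka$, $\uu_p=\uu\cap\pe$, and so on. Put
\[ S=\dim\uu_k,\qquad \xi=\lambda+\rho(\uu). \]
The element $\xi$ is central in $\el$ and fixed by $K_L$. The face of $\cZ$ on which $\langle\lambda,\cdot\rangle$ is maximal is $\rho(\uu)+\cZ_L$, where $\cZ_L$ is the polytope attached to $L$. Therefore
\begin{equation}\label{face}
\lambda(\mu)=\lambda\iff\mu+2\rho_c\in\xi+\cZ_L .
\end{equation}

\begin{lemma}\label{convex}
Let $x\in\xi+\cZ_L$.
\begin{enumerate}[(a)]
\item For every root $\alpha$ of $\te$ in $\uu_k$, we have $\langle x,\alpha^\vee\rangle>1$.
\item If $s$ is the sum of a nonempty sublist of the weights of $\uu$, then $\mathrm{dist}(x-s,\cZ)<|\lambda|$ and $|x-s|<|x|$.
\end{enumerate}
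\end{lemma}

\begin{proof}
Write $x=\lambda+z$, with $z$ in the face $\rho(\uu)+\cZ_L$.

(a) It suffices to show that $\langle z,\alpha^\vee\rangle\geq1$ when $z$ is a vertex, attached to a generic $H$ near $\lambda$. The weights of $\ka$ contribute at least $1$. Among the weights $\beta$ of $\pe$ with $\beta(H)>0$, those with $(s_\alpha\beta)(H)>0$ contribute $0$ in total, and the others have $\langle\beta,\alpha^\vee\rangle>0$.

(b) For $0\leq\varepsilon\leq1$ the point $z-(1-\varepsilon)s$ lies in $\cZ$. Its distance to $x-s$ is $|\lambda-\varepsilon s|$, which is less than $|\lambda|$ for small $\varepsilon>0$. Next,
\[ |x-s|^2-|x|^2=-2\langle\lambda,s\rangle+\big(|z-s|^2-|z|^2\big). \]
The last term is affine in $z$. It is nonpositive at each vertex of the face, because $z-s\in\cZ$ and all vertices of $\cZ$ have the same length.
\end{proof}

By (a), $\lambda(\mu)$ is dominant. For $H\in i\ka_\R$, let $m_V(H)$ be the largest eigenvalue of $H$ on a finite-dimensional $K$-module $V$, and put
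\[ c(H)=\tfrac14\big(\tr_\pe|\ad H|-\tr_\ka|\ad H|\big). \]

\begin{lemma}\label{sup}
Let $\mu$ be a $K$-type.
\begin{enumerate}[(a)]
\item We have $\ell(\mu)=\max_{|H|\leq1}\,(m_\mu(H)-c(H))$. The $H$ such that $|H|=\ell(\mu)$ and $m_\mu(H)-c(H)=|H|^2$ form the $K$-orbit of $\lambda(\mu)$. We call this orbit the \emph{class} of $\mu$.
\item For $\chi\in\ag$, the function $c$ of $L_\chi$ is the restriction of that of $G$. Hence every $K_\chi$-type occurring in $\mu$ has height at most $\ell(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The $K^\circ$-types in $\mu$ are conjugate, so we may assume $K$ connected and $H$ dominant. Then
\[ m_\mu(H)-c(H)=\langle\mu+2\rho_c,H\rangle-\max_{z\in\cZ}\langle z,H\rangle\leq\langle\lambda(\mu),H\rangle, \]
with equality at $H=\lambda(\mu)$. Apply the Cauchy--Schwarz inequality.

(b) The map $\ad\chi$ is a $\ka_\chi$-isomorphism from $\ka/\ka_\chi$ onto $\pe/(\pe\cap\el_\chi)$.
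\end{proof}

Let $\eta\in i\ka_\R$ be central in $\g$ and fixed by $K$. We call a finite-dimensional $K$-module $V$ \emph{$\eta$-small} if
\[ m_V(H)\leq\langle\eta,H\rangle+c(H)\qquad\text{for all }H\in i\ka_\R. \]
By the computation above, this means that each highest weight $\tau$ of $V$ satisfies $\tau+2\rho_c\in\eta+\cZ$. By Lemma \ref{sup}(b), such a module remains $\eta$-small for each $L_\chi$.

Now let $\lambda$ be dominant. For a $K$-type $\mu$ of class $\lambda$, define the $K_L$-module
\[ \tau(\mu)=(\text{top eigenspace of $\lambda$ in $\mu$})\otimes\textstyle\bigwedge^S\uu_k . \]

\begin{lemma}\label{tau}
The map $\mu\mapsto\tau(\mu)$ is a bijection from the $K$-types of class $\lambda$ onto the $\xi$-small $K_L$-types. It preserves norms.
\end{lemma}

\begin{proof}
Suppose $K$ connected, so that $K_L$ is connected too. The highest weights are related by $\tau+2\rho_c^L=\mu+2\rho_c$. In view of \eqref{face}, we need only check that the weight $\mu$ obtained in this way from a $\xi$-small $\tau$ is dominant. For a simple root $\alpha$ in $\uu_k$, the integer $\langle\mu,\alpha^\vee\rangle$ exceeds $-1$ by Lemma \ref{convex}(a). The other simple roots lie in $\el$.

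In general, $K'=K^\circ K_L$ is the stabilizer of the $K^\circ$-orbit of $\lambda$. A $K$-type of class $\lambda$ is induced from the $K'$-type formed by those of its $K^\circ$-constituents whose parameter is $\lambda$, and this gives a bijection. In the connected case $\tau$ is an equivalence of semisimple categories, and it is compatible with conjugation by $K_L$. Since $K'/K^\circ=K_L/K_L^\circ$, it matches the relevant $K'$-types and $K_L$-types.
\end{proof}

\section{A Harish-Chandra isomorphism for small $K$-types}\label{sec:HC}

The results of this section will be applied to $L$, with $\eta=\xi$. Given finite-dimensional $K$-modules $V$ and $V'$, let $\cB(V,V')$ be the space of $M'$-equivariant polynomial maps $\ag\to\Hom(V,V')$.

Choose an Iwasawa subalgebra $\n$. Then $P_1(V)/\n P_1(V)=\Sym(\ag)\otimes V$. So a morphism $u:P_1(V)\to P_1(V')$ induces a polynomial map $\ag\to\Hom_M(V,V')$. Let $\gamma_1(u)$ be this map, after the usual shift by $\rho$. A morphism $u:P_0(V)\to P_0(V')$ is a $K$-equivariant polynomial map $\pe\to\Hom(V,V')$; let $\gamma_0(u)$ be its restriction to $\ag$.

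For every $t$, the space of morphisms $P_t(V)\to P_t(V')$ is $\Hom_K(V,\Sym(\pe)\otimes V')$. If $u$ is homogeneous of degree $d$, then $\gamma_1(u)$ has degree at most $d$, and its term of degree $d$ is $\gamma_0(u)$. Hence
\begin{equation}\label{gammat}
\gamma_t(u)(\nu)=t^d\,\gamma_1(u)(\nu/t)
\end{equation}
is polynomial in $t$, and has the right value at $t=0$. Each $\gamma_t$ respects composition, as one sees for $t\neq0$ by using $\phi_t$.

\begin{proposition}\label{HC}
Let $V$ and $V'$ be nonzero and $\eta$-small. Then $\m$ is abelian and acts on $V$ by $\eta$. For every $t$, the map $\gamma_t$ is a bijection from $\Hom(P_t(V),P_t(V'))$ onto $\cB(V,V')$.
\end{proposition}

\begin{proof}
For $H\in i\m_\R$, Lemma \ref{sup}(b) gives $c(H)=-\frac14\tr_\m|\ad H|$. On the other hand $0\leq m_V(H)+m_V(-H)\leq2c(H)$. So $c(H)=0$ and $H$ acts by $\langle\eta,H\rangle$. This proves the first assertion. By \eqref{gammat}, it remains to treat $t=0$ and $t=1$.

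\emph{Step 1: $K$ is connected and $[\g_\R,\g_\R]$ has real rank at most one.} Rank zero is trivial. In rank one, since $\m$ is abelian, the derived algebra is $\mathfrak{sl}(2,\C)$, $\mathfrak{su}(2,1)$ or $\mathfrak{sl}(2,\R)$. The centre of $\g$ only contributes polynomial variables, and we ignore it.

In the first two cases $\m$ generates $\ka$ as an ideal. So $\ka$ acts on $V$ and $V'$ by $\eta$, and the assertion reduces to the theorems of Chevalley and Harish-Chandra on spherical invariants.

For $\mathfrak{sl}(2,\R)$, let $a=E_{11}-E_{22}$, $h=i(E_{21}-E_{12})$, and
\[ 2e=a+h+2iE_{12},\qquad 2f=a-h-2iE_{12}. \]
Then $h$ spans $\ka$, and $e,f\in\pe$ have weights $2,-2$. We have $c(h)=1$, so we may assume that $V$ and $V'$ are characters, with weights $y,y'\in[-1,1]$. Since $\exp(i\pi h)\in M$, both sides vanish unless $y-y'\in\{0,\pm2\}$. The nontrivial Weyl element is represented by $\exp(i\pi h/2)$.

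If $y=y'$, then $\cB(V,V')$ consists of the even polynomials. The morphisms are the polynomials in the Casimir element (in $ef$ if $t=0$), and the assertion is clear. If $y=1$ and $y'=-1$, then $\cB(V,V')$ consists of the odd polynomials, and the morphisms form a free module over the previous algebra, generated by $e$. Take $\n=\C E_{12}$. The shift replaces $a$ by $a+1$, so
\[ \gamma_1(2e)=(a+1)+y'=a=\gamma_0(2e). \]
The remaining case is the same, with $f$ in place of $e$.

\emph{Step 2: $t=0$.} The map $\gamma_0$ is injective because $K\cdot\ag_\R=\pe_\R$. As $K=K^\circ M'$, it suffices to prove surjectivity for connected $K$. We argue by induction on the real rank $d$ of the derived algebra, and may assume $d\geq2$.

Let $b\in\cB(V,V')$. The regular semisimple set of $\pe$ is $K_\C\times_{M'_\C}\ag_{\mathrm{reg}}$, so $b$ extends to an equivariant rational map $\tilde b$ on $\pe$. Let $X\in\pe$ have noncentral semisimple part $\chi$; after conjugation, $\chi\in\ag$. By induction, $b$ extends to a $K_\chi^\circ$-equivariant polynomial on $\pe\cap\el_\chi$. Hence the pullback of $\tilde b$ by the action map $K_\C\times(\pe\cap\el_\chi)\to\pe$ is regular. This map is a submersion at $(1,X)$, because $\ad X$ is invertible on $\g/\el_\chi$. So $\tilde b$ is regular at $X$. The elements with central semisimple part form a subvariety of codimension $d\geq2$ \cite{KR}. Therefore $\tilde b$ is a polynomial.

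\emph{Step 3: $t=1$.} We first show that $\gamma_1(u)$ is $M'$-equivariant. This is clear for the subgroup of $M'$ normalizing $\n$. Let $\alpha$ be a simple restricted root, and let $\chi\in\ag_\R$ be dominant and orthogonal to no simple root but $\alpha$. Take coinvariants in two stages, starting with the nilradical of $\el_\chi+\n$. This shows that $\gamma_1(u)$ is in the image of the map $\gamma_1$ of $L_\chi^\circ$, up to a translation fixed by $s_\alpha$. By Step 1 it is equivariant under $M'\cap K_\chi^\circ$. These subgroups together generate $M'$.

Thus $\gamma_1$ is a filtered map into $\cB(V,V')$, and its associated graded map $\gamma_0$ is bijective. So $\gamma_1$ is bijective.
\end{proof}

Since $\m\oplus\ag$ is a Cartan subalgebra, $\gamma_1$ sends $z\in Z(\g)^K$ to the scalar function $\nu\mapsto z(\eta+\nu)$.

\begin{lemma}\label{samenorm}
If $\tau$ and $\tau'$ are $\eta$-small $K$-types and $\Hom_M(\tau,\tau')\neq0$, then $\|\tau\|=\|\tau'\|$.
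\end{lemma}

\begin{proof}
For a restricted root $\alpha$, let $\ka^\alpha$ be the orthogonal complement of $\m$ in the centralizer of $\ker\alpha$ in $\ka$. By Step 1 above, there are two possibilities. Either $\ka^\alpha$ acts by $\eta$; or it is spanned by an element $h$ with eigenvalues in $[-1,1]$ and with $\exp(i\pi h)\in M$, so that $h^2$ is a function of $\exp(i\pi h)$. In both cases, every $T\in\Hom_M(\tau,\tau')$ commutes with $H^2$ for $H$ in $\m$ or in $\ka^\alpha$.

The space $i\ka_\R$ has an orthonormal basis made of such elements. So $T$ commutes with the Casimir element of $\ka$, and $|\tau+\rho_c|=|\tau'+\rho_c|$.

Some Cartan subalgebra of $\ka$ also has such a basis: apply to $\m\oplus\ag$ the Cayley transforms along a suitable set of strongly orthogonal real roots. So $T$ commutes with the Laplacian of that Cartan subalgebra, whose largest eigenvalue on $\tau$ is $|\tau|^2$. In degree zero, Proposition \ref{HC} says that $\tau'$ is irreducible under $M'$. It is therefore spanned by the images of the maps $T$, whence $|\tau'|\leq|\tau|$. By symmetry $|\tau'|=|\tau|$. Finally,
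\[ |\tau+2\rho_c|^2=2|\tau+\rho_c|^2-|\tau|^2+2|\rho_c|^2. \qedhere \]
\end{proof}

\section{The Mackey--Higson isomorphism}

In this section, \emph{size} means either the norm or the height; the statements hold for both choices. In \S\S\ref{sec:coh}--\ref{sec:std} we fix a dominant $\lambda$ that is the class of some $K$-type. The subspaces $\el$, $\ub$ and $\qb=\el\oplus\ub$ are $\theta$-stable, so they define subalgebras $\el_t$, $\ub_t$, $\qb_t$ of $\g_t$.

\subsection{Two cohomological lemmas}\label{sec:coh}

For $X\in\cC_t$, let $\widehat X$ be the $K_L$-finite part of the product of the $K$-isotypic components of $X$. It is a $(\g_t,K_L)$-module.

\begin{lemma}\label{restr}
Let $\mu$ have class $\lambda$, and put $\tau=\tau(\mu)$. Suppose that $X\in\cC_t$ has no $K$-type of smaller size than $\mu$. Then restriction to $\ub_k$ gives
\[ \Hom_{K_L}\big(\tau,H^j(\ub_t,X)\big)=\begin{cases}\Hom_K(\mu,X)&\text{if }j=S,\\0&\text{otherwise.}\end{cases} \]
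The same holds with $\widehat X$ on the left-hand side. It also holds when $t$ is an indeterminate and $\g_t$ is viewed as a Lie algebra over $\C[t]$.
\end{lemma}

\begin{proof}
The Hochschild--Serre spectral sequence of the subalgebra $\ub_k\subset\ub_t$ has
\[ E_1^{p,q}=H^q\big(\ub_k,\Hom(\textstyle\bigwedge^p\ub_p,X)\big), \]
and its edge map is restriction. Filter $\bigwedge^p\ub_p$ by the eigenvalues of $\lambda$. We see that if $\tau$ occurs in $E_1^{p,q}$, then $\tau\otimes\bigwedge^p\ub_p$ shares a $K_L$-type with $H^q(\ub_k,\mu')$ for some $K$-type $\mu'$ of $X$.

The highest weights of the first module have the form $\tau-a$, where $a$ is the sum of a sublist of $p$ weights of $\uu_p$. By Kostant's theorem, each highest weight $\beta$ of the second satisfies
\[ \beta+2\rho_c^L=w(\mu'+2\rho_c)+b. \]
Here $w$ is in the Weyl group of $\ka$, and $b=\rho_c-w\rho_c$ is a sum of $S-q$ distinct roots of $\uu_k$. Hence $w(\mu'+2\rho_c)=x-(a+b)$, where $x=\tau+2\rho_c^L$ lies in $\xi+\cZ_L$.

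If $(p,q)\neq(0,S)$, Lemma \ref{convex}(b) shows that $\mu'$ has smaller norm and smaller height than $\mu$. This is excluded. If $(p,q)=(0,S)$, then $w=1$ and $\mu'$ has class $\lambda$. The eigenspace of $\lambda$ in $H^S(\ub_k,\mu')$ for the eigenvalue $\langle\xi,\lambda\rangle$ is $\tau(\mu')$, so $\mu'=\mu$ by Lemma \ref{tau}. This proves the formula. The two variants have the same proof; for $\widehat X$, sums over $\mu'$ become products.
\end{proof}

Let $\Pi$ be the Bernstein functor from $(\g_t,K_L)$-modules to $\cC_t$, and $\Pi_j$ its left derived functors. We use the following facts from \cite[Chapter II]{KV}, where the Lie algebra need not be reductive. The functor $\Pi$ is left adjoint to the exact functor $X\mapsto\widehat X$. The $\Pi_j$ commute with direct limits, and with restriction from $\g_t$ to $\ka$. For an $(\el_t,K_L)$-module $Y$, put
\[ \cL_j(Y)=\Pi_j\big(U(\g_t)\otimes_{U(\qb_t)}Y\big). \]
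Adjunction gives a spectral sequence, natural in $X$ and $Y$:
\begin{equation}\label{ss}
\Ext^i_{\g_t,K}(\cL_j(Y),X)\ \Longrightarrow\ \Ext^{i+j}_{\qb_t,K_L}(Y,\widehat X).
\end{equation}

\begin{lemma}\label{bottom}
Suppose that $\lambda$ acts on $Y$ by the scalar $\langle\xi,\lambda\rangle$.
\begin{enumerate}[(a)]
\item We have $\cL_j(Y)=0$ for $j>S$.
\item Every $K$-type of $\cL_j(Y)$ has height greater than $|\lambda|$, except for $K$-types of class $\lambda$ when $j=S$.
\item For $\mu$ of class $\lambda$, there is a natural isomorphism $\Hom_{K_L}(\tau(\mu),Y)\simeq\Hom_K(\mu,\cL_S(Y))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The case $\lambda=0$ is trivial. By the Poincar\'e--Birkhoff--Witt theorem, $U(\g_t)\otimes_{U(\qb_t)}Y$ has an increasing filtration by $(\ka,K_L)$-modules with subquotients $U(\ka)\otimes_{U(\qb_k)}F$. The first step has $F=Y$. In the others, $F$ is a $\lambda$-eigenspace of $\Sym^n(\uu_p)\otimes Y$ with $n\geq1$, on which $\ub_k$ acts by zero. For a $K$-type $\mu'$, adjunction gives
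\begin{equation}\label{bwb}
\Hom_K\big(\Pi_j(U(\ka)\otimes_{U(\qb_k)}F),\mu'\big)=\Hom_{K_L}\big(F,H^j(\ub_k,\mu')\big).
\end{equation}
This vanishes for $j>S$, which proves (a).

The eigenvalue of $\lambda$ on $F$ is at least $|\lambda|^2+\langle\rho(\uu),\lambda\rangle$, with equality only at the first step. Its eigenvalues on $H^j(\ub_k,\mu')$ are at most $m_{\mu'}(\lambda)+2\langle\rho(\uu_k),\lambda\rangle$, with equality only if $j=S$. Now $c(\lambda)=\langle\rho(\uu_p)-\rho(\uu_k),\lambda\rangle$. So if \eqref{bwb} is nonzero, then
\[ m_{\mu'}(\lambda)-c(\lambda)\geq|\lambda|^2, \]
and equality requires the first step and $j=S$. Lemma \ref{sup}(a) gives (b). It also shows that only the first step, in degree $S$, contributes $K$-types of class $\lambda$. For such a $K$-type $\mu'$, the right-hand side of \eqref{bwb} is $\Hom_{K_L}(Y,\tau(\mu'))$. With Lemma \ref{tau}, this gives (c).
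\end{proof}

\subsection{Standard modules}\label{sec:std}

Write $P_t^L$ for the functor $P_t$ of the group $L$. For $\mu$ of class $\lambda$, the element $\lambda$ acts on $P_t^L(\tau(\mu))$ by $\langle\xi,\lambda\rangle$. Define
\[ \Delta_t(\mu)=\cL_S\big(P^L_t(\tau(\mu))\big). \]
By Lemma \ref{bottom}(c), the inclusion of $\tau(\mu)$ in $P_t^L(\tau(\mu))$ gives a $K$-map $\iota:\mu\to\Delta_t(\mu)$.

\begin{proposition}\label{std}\leavevmode
\begin{enumerate}[(a)]
\item Suppose that $X\in\cC_t$ has no $K$-type of smaller size than $\mu$. Then $\iota$ induces an isomorphism $\Hom(\Delta_t(\mu),X)\simeq\Hom_K(\mu,X)$, and $\Ext^i(\Delta_t(\mu),X)=0$ for $i>0$.
\item For $\mu$ and $\mu'$ of class $\lambda$, the functor $\cL_S$ induces a bijection
\[ \Hom\big(P_t^L(\tau(\mu')),P_t^L(\tau(\mu))\big)\simeq\Hom\big(\Delta_t(\mu'),\Delta_t(\mu)\big). \]
\item Every $K$-type of $\Delta_t(\mu)$ either has the same class and the same norm as $\mu$, or has both larger height and larger norm.
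\end{enumerate}
\end{proposition}

\begin{proof}
(a) Put $\tau=\tau(\mu)$ and $Y=P_t^L(\tau)$. As $Y$ is projective, the abutment of \eqref{ss} in degree $n$ is
\begin{equation}\label{abut}
\Hom_{\el_t,K_L}\big(Y,H^n(\ub_t,\widehat X)\big)=\Hom_{K_L}\big(\tau,H^n(\ub_t,\widehat X)\big).
\end{equation}
For $X$ as in the statement, Lemma \ref{restr} says that this is $\Hom_K(\mu,X)$ for $n=S$, and zero otherwise.

Let $j$ be the smallest index with $\cL_j(Y)\neq0$. By Lemma \ref{bottom}(b) we may take $X=\cL_j(Y)$, using the height as size. The identity of $X$ then survives in \eqref{ss}, in total degree $j$. So $j=S$. By Lemma \ref{bottom}(a), $\cL_j(Y)$ vanishes for all $j\neq S$.

The spectral sequence therefore degenerates for every $X$, and gives the values stated in (a). It is compatible with restriction to $\ka$ and with the inclusion of $U(\ka)\otimes_{U(\qb_k)}\tau$ in $U(\g_t)\otimes_{U(\qb_t)}Y$. On abutments these operations induce the restriction map of Lemma \ref{restr}. So the isomorphism obtained is composition with $\iota$. Applying it to the quotient of $\Delta_t(\mu)$ by the submodule that $\iota(\mu)$ generates, we see that $\iota(\mu)$ generates $\Delta_t(\mu)$.

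(b) By (a) and Lemma \ref{bottom}, both sides are $\Hom_{K_L}(\tau(\mu'),Y)$, compatibly with $\cL_S$.

(c) If $\mu'$ has class $\lambda$ and occurs in $\Delta_t(\mu)$, then $\Hom_{K_L}(\tau(\mu'),Y)\neq0$. Proposition \ref{HC} and Lemmas \ref{samenorm} and \ref{tau} then give $\|\mu'\|=\|\mu\|$. All other $K$-types have larger height, by Lemma \ref{bottom}(b). So it suffices to show that any $K$-type $\mu'$ of smallest norm in $\Delta_t(\mu)$ satisfies $\ell(\mu')\leq\ell(\mu)$.

Let $X^*$ denote the $K$-finite dual of $X$. Duality preserves norms and heights of $K$-types. By (a), with the norm as size, there is a nonzero map $\Delta_t(\mu'^*)\to\Delta_t(\mu)^*$. Its transpose is a nonzero map $\Delta_t(\mu)\to\Delta_t(\mu'^*)^*$. Since $\iota(\mu)$ generates $\Delta_t(\mu)$, the type $\mu^*$ occurs in $\Delta_t(\mu'^*)$. Lemma \ref{bottom}(b), for the class of $\mu'^*$, gives $\ell(\mu)\geq\ell(\mu')$.
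\end{proof}

By (a) and (c), $\Delta_t(\mu)$ is the quotient of $P_t(\mu)$ by the submodule generated by the $K$-types of smaller size, whichever size is used.

\subsection{Construction of the isomorphism}

Let $r$ be the size of some $K$-type, and let $V_r$ be the sum of the finitely many $K$-types of size $r$. Let $\cC_t^{\geq r}$ and $\cC_t^{>r}$ be the full subcategories of modules all of whose $K$-types have size $\geq r$, respectively $>r$. Define the \emph{layer}
\[ \cA_{r,t}=\End\big(P_t(V_r)\big)\big/J, \]
where $J$ consists of the maps that factor through some $P_t(V')$, with $V'$ a sum of $K$-types of size $<r$. The same formula, with $t$ an indeterminate, defines a $\C[t]$-algebra $\mathbf A_r$ whose specializations are the $\cA_{r,t}$. Let $\mathcal H_t$ be the Hecke algebra of $(\g_t,K)$, and $e_r$, $e_{<r}$ the idempotents attached to the $K$-types of size $r$ and $<r$. Up to Morita equivalence, $\cA_{r,t}$ is the opposite of $e_r(\mathcal H_t/\mathcal H_te_{<r}\mathcal H_t)e_r$.

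For each class occurring in $V_r$, choose a dominant representative $\lambda$. Let $\ag_\lambda$, $\m_\lambda$, $M'_\lambda$ be the objects $\ag$, $\m$, $M'$ for the centralizer of $\lambda$. Let $F_{r,\lambda}$ be the sum of the $\tau(\mu)$, for $\mu$ of size $r$ and class $\lambda$. Put
\[ \cB_r=\prod_\lambda\big(\Sym(\ag_\lambda)\otimes\End F_{r,\lambda}\big)^{M'_\lambda}. \]
This algebra is finite over its central subalgebra $\prod_\lambda\Sym(\ag_\lambda)^{M'_\lambda}$. So each simple module is finite-dimensional and is \emph{supported} at a pair $(\lambda,\nu)$, with $\nu\in\ag_\lambda/M'_\lambda$. Each pair supports finitely many simple modules.

\begin{theorem}\label{main}
Let $G$ be any real reductive group.
\begin{enumerate}[(a)]
\item There is an isomorphism of $\C[t]$-algebras $\cB_r[t]\simeq\mathbf A_r$. In particular the layers $\cA_{r,0}$ and $\cA_{r,1}$ are isomorphic.
\item For every $t$, the functor $\Hom_K(V_r,-)$ induces an equivalence from $\cC_t^{\geq r}/\cC_t^{>r}$ onto the category of right $\cB_r$-modules.
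\item On simple objects, these equivalences give a bijection $\cM$ from irreducible $(\g_0,K)$-modules onto irreducible $(\g,K)$-modules. It is the same for both sizes, and it preserves lowest $K$-types with their multiplicities.
\end{enumerate}
\end{theorem}

\begin{proof}
First fix $t\in\C$, and let $\Delta$ be the sum of the $\Delta_t(\mu)$ for $\mu$ of size $r$. It is the quotient of the projective module $P_t(V_r)$ by the submodule that the smaller $K$-types generate. Hence $\End\Delta=\cA_{r,t}$. By Proposition \ref{std}(c), there are no nonzero maps between summands of different classes. Propositions \ref{std}(b) and \ref{HC} thus give
\begin{equation}\label{iso}
\cB_r\ \xrightarrow{\ \gamma_t^{-1}\ }\ \prod_\lambda\End\big(P_t^L(F_{r,\lambda})\big)\ \xrightarrow{\ \cL_S\ }\ \cA_{r,t},
\end{equation}
and both maps are isomorphisms. The module $\Delta$ is a finitely generated projective object of $\cC_t^{\geq r}$. It represents $\Hom_K(V_r,-)$, whose kernel is $\cC_t^{>r}$. This proves (b), by Gabriel's description of quotient categories.

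By the naturality of \eqref{ss} and \eqref{abut}, the action of $\cB_r$ on
\begin{equation}\label{action}
\Hom_K(V_r,X)=\bigoplus_\lambda\Hom_{\el_t,K_L}\big(P_t^L(F_{r,\lambda}),H^S(\ub_t,X)\big)
\end{equation}
is precomposition, through $\gamma_t^{-1}$.

Now let $t$ be an indeterminate, and give degree $1$ to $t$, $\pe$ and $\ag_\lambda$. Formula \eqref{gammat} defines a graded map of free $\C[t]$-modules. It is bijective modulo $t$, hence bijective. By Lemma \ref{restr}, \eqref{action} remains valid over $\C[t]$. So $\cB_r[t]$ acts naturally on $\Hom_K(V_r,X)$, for every family $X$ without $K$-types of size $<r$. Yoneda's lemma gives a graded homomorphism $\cB_r[t]\to\mathbf A_r$ whose specializations are the isomorphisms \eqref{iso}. It is surjective by the graded Nakayama lemma. It is injective because all its specializations are. This proves (a).

The simple objects of $\cC_t^{\geq r}/\cC_t^{>r}$ are the irreducible modules whose smallest $K$-types have size $r$. Such a module is a quotient of some $\Delta_t(\mu)$. By Proposition \ref{std}(c), its $K$-types of smallest norm are its $K$-types of smallest height, and they have a single class. By Lemma \ref{samenorm}, changing the size only regroups the direct factors of the algebras $\cB_r$. Finally, \eqref{iso} matches the idempotents attached to individual $K$-types. This proves (c).
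\end{proof}

The choices of $\lambda$, $\ag_\lambda$ and $\n$ are unique up to $K$-conjugacy, so the isomorphism $\cA_{r,0}\simeq\cA_{r,1}$ does not depend on them.

We shall need infinitesimal characters. By the Casselman--Osborne theorem, $z\in Z(\g)^K$ acts on $H^S(\ub,X)$ through the element $\Lambda\mapsto z(\Lambda-\rho(\uu))$ of $Z(\el)^{K_L}$. Combine this with \eqref{action} and the remark after Proposition \ref{HC}. We find that for $t\neq0$, an irreducible module supported at $(\lambda,\nu)$, viewed as a $\g$-module through $\phi_t$, has infinitesimal character
\begin{equation}\label{infchar}
\lambda+\nu/t\ \in\ \m_\lambda\oplus\ag_\lambda .
\end{equation}
In particular, every irreducible $(\g,K)$-module $X$ with infinitesimal character $\Lambda$ satisfies
\begin{equation}\label{ineq}
\ell(X)\leq|\re\Lambda|.
\end{equation}

\begin{remark}
Evaluation at regular points of the spaces $\ag_\lambda$ maps $\cB_r$ onto semisimple algebras, and these evaluations separate points. So $\mathbf A_r$ has zero Jacobson radical. The morphism of \cite{GE}, whose kernel lies in every primitive ideal, is therefore injective for every $G$.
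\end{remark}

\section{The bijection for tempered representations}\label{sec:temp}

In this section the size is the height. For $\mu\in\widehat K$, define
\[ \bV_G(\mu)=\cM\big(\bM_0(0,\mu)\big). \]
This module contains $\mu$ once, and its other $K$-types have larger height and norm. The isomorphism $\cB_r\simeq\cA_{r,0}$ is graded, and $\pe$ acts by zero on $\bM_0(0,\mu)$. So the support is $(\lambda(\mu),0)$, and $\bV_G(\mu)$ has infinitesimal character $\lambda(\mu)$.

\subsection{Parabolic induction}

Let $(\chi,\sigma)$ be a Mackey parameter. Let $\n_\chi$ be the sum of the restricted root spaces that are positive on $\re\chi+\varepsilon\im\chi$ for small $\varepsilon>0$, and put $Q_\chi=L_\chi\exp(\n_{\chi,\R})$. Using normalized induction, set
\[ \bM(\chi,\sigma)=\Ind_{Q_\chi}^G\big(\bV_{L_\chi}(\sigma)\otimes e^\chi\big). \]
Let $\Lambda_\sigma\in i\ka_{\chi,\R}$ be the parameter $\lambda(\sigma)$ for the group $L_\chi$. The module $\bM(\chi,\sigma)$ has infinitesimal character $\Lambda_\sigma+\chi$.

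\begin{proposition}\label{induction}
Put $r=|\Lambda_\sigma|$. Then $\bM(\chi,\sigma)$ and $\bM_0(\chi,\sigma)$ both have smallest height $r$. Exactly one composition factor of $\bM(\chi,\sigma)$ has $K$-types of height $r$, and it is $\cM(\bM_0(\chi,\sigma))$. If this factor is supported at $(\lambda,\nu)$, then $\nu$ is conjugate to $\chi$ under $\mathrm{Int}(\g)\Ad(K)$.
\end{proposition}

\begin{proof}
Put $Y=\bV_{L_\chi}(\sigma)$, and let $I=\Ind_{K_\chi}^KY$ be the $K$-module underlying $\bM(\chi,\sigma)$. By Lemma \ref{sup}(b), its $K$-types have height at least $r$, and those of height $r$ all come from $\sigma$. The module $\Ind_{Q_\chi}^GY$ has the same $K$-types, and has infinitesimal character $\Lambda_\sigma$. Applying \eqref{ineq} to one of its irreducible subquotients shows that the height $r$ does occur.

For $t\neq0$, let $I_t$ be $\Ind_{Q_\chi}^G(Y\otimes e^{\chi/t})$, viewed as a $\g_t$-module through $\phi_t$. In the compact picture on $I$, an element $X$ of $\pe$ acts by
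\[ (Xf)(k)=\langle\chi,\Ad(k^{-1})X\rangle f(k)+t\,(D_Xf)(k), \]
where $D_X$ does not depend on $t$. So the $I_t$ form a family over $\C[t]$. Its fibre $I_0$ is the sum of the $\bM_0(\chi,\sigma')$, over the $K_\chi$-types $\sigma'$ of $Y$ counted with multiplicity.

Consider the finite-dimensional $\cB_r$-modules $E_t=\Hom_K(V_r,I_t)$. The module $E_0$ is the simple module attached to $\bM_0(\chi,\sigma)$. By Theorem \ref{main}(a), the trace on $E_t$ of each $b\in\cB_r$ is a polynomial in $t$. We show that it is constant.

Let $t\neq0$, and let $(\lambda,\nu)$ support a composition factor of $E_t$. By \eqref{infchar},
\[ \nu=t\,(w\Lambda_\sigma-\lambda)+w\chi . \]
Here $w$ is one of the finitely many isomorphisms, induced by $\mathrm{Int}(\g)\Ad(K)$, from a fixed Cartan subalgebra containing $\Lambda_\sigma$ and $\chi$ onto $\m_\lambda\oplus\ag_\lambda$. Suppose that the same pair $(\lambda,w)$ arises for two values of $t$. Then $w\Lambda_\sigma-\lambda$ lies in $\ag_\lambda$, so it is orthogonal to $\lambda$. As $w\Lambda_\sigma$ and $\lambda$ are real and have the same length $r$, they are equal, and $\nu=w\chi$.

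Thus, for all but finitely many $t$, the composition factors of $E_t$ are supported in the finite set of pairs $(\lambda,w\chi)$. The trace of $b$ then takes finitely many values, so it is constant. Hence every $E_t$ has the same character as the simple module $E_0$, and is isomorphic to it. Take $t=1$ and apply Theorem \ref{main}(b).
\end{proof}

\subsection{Input from harmonic analysis}

For connected groups with compact centre whose derived group has finite centre, we use two classical results (see \cite[\S\S5.2, 6.7, 8.7]{Wa} and \cite{AS}).
\begin{enumerate}[(H1)]
\item Every irreducible tempered representation embeds in some $\Ind_{M_PA_PN_P}^G(\delta\otimes e^{i\nu})$, with $\delta$ a discrete series representation of $M_P$ and $\nu$ real.
\item Discrete series exist only if $\te$ is a Cartan subalgebra of $\g$. They are then indexed by the regular $K$-dominant $\Lambda\in i\te_\R$ with $\Lambda-\rho$ integral, where $\rho$ is the half-sum of the roots positive on $\Lambda$. The one indexed by $\Lambda$ has infinitesimal character $\Lambda$ and contains the $K$-type $\Lambda+\rho-2\rho_c$. The highest weights of its other $K$-types are obtained from this one by adding positive noncompact roots.
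\end{enumerate}

\begin{lemma}\label{analysis}
Let $G$ be any real reductive group.
\begin{enumerate}[(a)]
\item If $\pi$ is irreducible and tempered, with infinitesimal character $\Lambda$, then $\ell(\pi)\geq|\re\Lambda|$.
\item Let $\mu$ be a $K$-type of class $\lambda$, with $\ag_\lambda$ central in $\g$. Then $\mu$ occurs in an irreducible tempered representation with infinitesimal character $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
By restriction to $G^\circ$ and induction from it, we may assume $G$ connected. In a unitary representation, the centre of $\g$ contributes equally to $\ell(\pi)^2$ and to $|\re\Lambda|^2$. So we may replace $G$ by the simply connected group $\widetilde G$ with Lie algebra $[\g_\R,\g_\R]$. The subgroup $\widetilde K$ may be noncompact, but its irreducible unitary representations have highest weights, and the height is a continuous function of the highest weight. The centre $Z$ of $\widetilde G$ is finitely generated. The quotients $G_n=\widetilde G/Z^{n!}$ have finite centre.

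(a) Suppose first that $\pi$ factors through some $G_n$. By (H1), each $K$-type $\mu$ of $\pi$ contains a $(K\cap M_P^\circ)$-type of a discrete series representation of $M_P^\circ$. The parameter $\Lambda'$ of the latter has length $|\re\Lambda|$. By (H2) and Lemma \ref{sup}(b),
\[ m_\mu(\Lambda')\geq|\Lambda'|^2+c(\Lambda'), \]
so $\ell(\mu)\geq|\Lambda'|$.

In general, $\pi$ is weakly contained in $L^2(\widetilde G)$. This is weakly contained in $\bigoplus_nL^2(G_n)$, since the subgroups $Z^{n!}$ have trivial intersection. So $\pi$ is a limit of irreducible tempered representations $\pi_j$ of the groups $G_n$. Their infinitesimal characters converge to that of $\pi$, and each $\widetilde K$-type of $\pi$ is a limit of $\widetilde K$-types of the $\pi_j$. The inequality passes to the limit.

(b) The hypothesis gives $\el=\m_\lambda\oplus\ag_\lambda$, which is abelian by Proposition \ref{HC}. So $\widetilde G$ has equal rank, $\lambda$ is regular, and $\mu=\lambda+\rho-2\rho_c$ by \eqref{face}. Twisting $\mu$ by characters of $\widetilde K$, we find types $\mu_j\to\mu$, each of which factors through some $G_n$. For large $j$, (H2) gives a discrete series representation containing $\mu_j$, with infinitesimal character $\lambda_j\to\lambda$.

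Let $\varphi_j$ be the diagonal coefficient of a unit highest weight vector of $\mu_j$. By \cite{CHH}, $|\varphi_j|\leq(\dim\mu)\,\Xi$, where $\Xi$ is Harish-Chandra's function. The $\varphi_j$ are eigenfunctions, with bounded eigenvalues, of the elliptic operator $\Omega_\g-2\Omega_\ka$ formed from the Casimir elements. So a subsequence converges in $C^\infty$. The limit is positive definite, equals $1$ at the identity, has type $\mu$ and infinitesimal character $\lambda$, and satisfies the same bound. The unitary representation that it generates is admissible and tempered. Any irreducible summand containing $\mu$ will do.
\end{proof}

\subsection{The bijection}

\begin{theorem}\label{temp}
Let $G$ be any real reductive group.
\begin{enumerate}[(a)]
\item The map $\bV_G$ is a bijection from $\widehat K$ onto the irreducible tempered representations with real infinitesimal character. The only lowest $K$-type of $\bV_G(\mu)$ is $\mu$, and it has multiplicity one.
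\item For every tempered Mackey parameter, $\bM(\chi,\sigma)$ is irreducible and tempered, and equals $\cM(\bM_0(\chi,\sigma))$.
\item The map $\cM$ restricts to a bijection $\widehat{G_0}\to\widehat G^{\mathrm{temp}}$, which preserves lowest $K$-types with their multiplicities.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{induction}, the infinitesimal character $\Lambda$ of $\pi=\cM(\bM_0(\chi,\sigma))$ satisfies
\begin{equation}\label{lengths}
|\re\Lambda|^2=\ell(\pi)^2+|\re\chi|^2,\qquad|\im\Lambda|=|\im\chi|.
\end{equation}
If $\pi$ is tempered, Lemma \ref{analysis}(a) forces $\re\chi=0$. If moreover $\Lambda$ is real, then $\chi=0$ and $\pi=\bV_G(\sigma)$.

We show by induction on $\dim G$ that $\bV_G(\mu)$ is tempered. It suffices to find an irreducible tempered $\pi$ that contains $\mu$ and has a real infinitesimal character of length $r=\ell(\mu)$. Indeed such a $\pi$ is some $\bV_G(\sigma)$, with $\ell(\sigma)=r$ by \eqref{lengths}, and therefore $\sigma=\mu$.

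Let $\lambda=\lambda(\mu)$. If $\ag_\lambda$ is central in $\g$, use Lemma \ref{analysis}(b). Otherwise choose a noncentral $\nu\in\ag_\lambda$. Evaluation at $\nu$ makes the dual of $F_{r,\lambda}$ a right $\cB_r$-module. One of its composition factors is not killed by the idempotent of $\mu$. That factor corresponds to some $\bM_0(\chi,\sigma)$ having $\mu$ as a lowest $K$-type. By Proposition \ref{induction}, $\chi$ is not central and $|\Lambda_\sigma|=r$. By the inductive hypothesis, $\bV_{L_\chi}(\sigma)$ is tempered. So $\Ind_{Q_\chi}^G\bV_{L_\chi}(\sigma)$ is tempered, contains $\mu$, and has infinitesimal character $\Lambda_\sigma$. Take for $\pi$ an irreducible summand containing $\mu$. This proves (a).

Now let $\chi$ be imaginary. By (a), $\bM(\chi,\sigma)$ is unitary and tempered, so it is a direct sum of irreducible modules. By \eqref{ineq}, each summand has a $K$-type of height at most $|\Lambda_\sigma|$. By Proposition \ref{induction} there is only one summand, and it is $\cM(\bM_0(\chi,\sigma))$. This proves (b). Part (c) follows from (b), the first paragraph, and Theorems \ref{G0} and \ref{main}(c).
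\end{proof}

\begin{remark}
When $G$ is as in \cite{Af}, parts (a) and (b) show that $\cM$ is the tempered bijection constructed there. The admissible bijections agree too, by Proposition \ref{induction} and Vogan's theorem that a Langlands quotient contains the lowest $K$-types of its standard module \cite{V81}.
\end{remark}

\section{Two extensions}\label{sec:ext}

\subsection{Derived categories}

\begin{theorem}\label{derived}\leavevmode
\begin{enumerate}[(a)]
\item For every $t$, the bounded derived category of finitely generated $(\g_t,K)$-modules has a semiorthogonal decomposition whose components are the categories of perfect complexes over the algebras $\cB_r$.
\item The Hecke algebras of $G$ and $G_0$ have isomorphic Hochschild homology: both are $\bigoplus_r\mathrm{HH}_*(\cB_r)$. The same holds for cyclic homology, and for the corner algebras defined by bounding the size of the $K$-types.
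\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Delta_r$ be the sum of the $\Delta_t(\mu)$ for $\mu$ of size $r$. By Proposition \ref{std}, $\mathrm{RHom}(\Delta_r,\Delta_s)$ is zero for $r<s$, and is $\cB_r$ for $r=s$. The category $\cC_t$ has global dimension at most $\dim\pe$, by the relative Koszul resolution, and $U(\g_t)$ is noetherian. So the modules $P_t(V_r)$ generate the derived category.

It remains to show that the $P_t(V_s)$ with $s\leq r$, and the $\Delta_s$ with $s\leq r$, generate the same thick subcategory. Let $N$ be the kernel of $P_t(V_r)\to\Delta_r$. By Proposition \ref{std}(a), $\Ext^i(N,X)=0$ for all $i\geq0$ and all $X\in\cC_t^{\geq r}$. A finitely generated module with this property is generated by its $K$-types of size $<r$. So it is a quotient of some $P_t(V')$, with $V'$ made of such $K$-types, and the kernel has the same property. After at most $\dim\pe$ steps the kernel is projective, hence a summand of such a module. Thus $N$ lies in the thick subcategory generated by the $P_t(V_s)$ with $s<r$. Induction on $r$ gives (a).

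The corner algebra for the $K$-types of size at most $r$ is Morita equivalent to the opposite of $\End(\bigoplus_{s\leq r}P_t(V_s))$. Its perfect complexes therefore form the subcategory just considered. Hochschild and cyclic homology are additive for semiorthogonal decompositions \cite{Ke}, and they commute with filtered unions. This gives (b).
\end{proof}

\begin{remark}
The layers cannot be glued into an equivalence $\cC_0\simeq\cC_1$ when $\g_\R$ has a noncompact simple factor. In $\cC_0$, the modules $\bM_0(0,\mu)$ and $\bM_0(0,\mu')$ have a nonsplit extension whenever $\mu'\subset\pe\otimes\mu$. So infinitely many simple objects are linked to the trivial one. In $\cC_1$, linked simple objects have the same infinitesimal character, and by \eqref{infchar} and \eqref{ineq} only finitely many share a given one.
\end{remark}

\subsection{Groups with noncompact $K$}\label{sec:centre}

Finally, let $G$ be any Lie group with finitely many components and reductive Lie algebra, for instance the universal cover of $\mathrm{Sp}(2n,\R)$. Let $K$ be the inverse image of a maximal compact subgroup of $\Ad(G)$. Let $\pe_\R$ be the orthogonal complement of $\ka_\R\cap[\g_\R,\g_\R]$ in $[\g_\R,\g_\R]$ for the Killing form, and put $G_0=K\ltimes\pe_\R$. For the groups of \S\ref{notation} this is the same motion group as before; the split part of the centre has merely been moved into $K$. Temperedness is defined as in \S\ref{notation}.

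\begin{theorem}\label{all}
For every Lie group $G$ with finitely many components and reductive Lie algebra, there is a natural bijection $\widehat{G_0}\to\widehat G^{\mathrm{temp}}$, which preserves lowest $K$-types with their multiplicities.
\end{theorem}

\begin{proof}
We adapt a device of Wolf \cite{Wo}. Let $Z$ be the centre of $G^\circ$. It is normal in $G$ and in $G_0$, and $K/Z$ is compact. In an irreducible unitary representation of either group, $Z$ acts through a finite orbit $O$ of characters under $G/G^\circ$.

Fix $O$. Let $T=\mathrm U(1)^O$, on which $G$ acts by permuting the factors, and let $j:Z\to T$ be the homomorphism given by $O$. Put
\[ G'=(T\rtimes G)\big/\{(j(z)^{-1},z):z\in Z\}. \]
This is a real reductive group in the sense of \S\ref{notation}. Its maximal compact subgroup is $(T\rtimes K)/Z$, and its motion group is $G'_0=(T\rtimes G_0)/Z$.

The irreducible unitary representations of $G$ with orbit $O$ correspond bijectively to those of $G'$ in which $T$ acts through its coordinate characters. This correspondence preserves temperedness, and there is a similar one for $G_0$ and $G'_0$. The bijection of Theorem \ref{temp} for $G'$ preserves lowest $K$-types, hence also the set of characters of $T$ that occur. It therefore restricts to the required bijection above $O$. Taking the union over all $O$ completes the proof.
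\end{proof}

\end{document}
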